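# Global exact controllability in arbitrary time for nonlinear Schrödinger equations on tori and rectangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rosier and Zhang proved that nonlinear Schrödinger equations on tori and rectangles of dimension $n\ge2$ are exactly controllable from any open set between sufficiently small states. We remove the smallness assumption for a class of nonlinearities containing all $\lambda|u|^{2p}u$. Any two states of subcritical Sobolev regularity can be joined, in any prescribed time, by a control supported in any prescribed nonempty open set. The equation may be focusing or energy-supercritical. The proof uses resonant collisions of fast wave packets that are emitted and absorbed in the control region.

## 1. Introduction

Let $n\ge2$ and $l_1,\dots,l_n>0$. Put
$$\Lambda=\prod_j 2l_j\mathbb Z,\qquad \Lambda^*=\prod_j\frac{\pi}{l_j}\mathbb Z,\qquad M=\mathbb R^n/\Lambda,\qquad \Omega=\prod_j(0,l_j).$$
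We study
$$iu_t+\Delta u+F(u)=h,\qquad \operatorname{supp}h\subset[0,T]\times\omega,\tag{1}$$
either on the torus $M$, or on $\Omega$ with homogeneous Dirichlet or Neumann conditions. The state space $\mathcal H^s$ is the domain of $(1-\Delta)^{s/2}$ with the chosen boundary condition. The nonlinearity is a polynomial with complex coefficients,
$$F(u)=\lambda u^{\alpha_1}\bar u^{\alpha_2}+\sum_{2\le i+j<m}\lambda_{ij}u^i\bar u^j,\qquad m=\alpha_1+\alpha_2,\quad\lambda\ne0.\tag{2}$$

### Previous results

*Small data.* Rosier and Zhang [RZ, Theorem 3.1, Corollaries 3.7 and 3.8] treat monomials $F$. For every $T>0$ and every nonempty open $\omega$, they prove exact controllability between **small** states of $\mathcal H^s$. They require $s>\frac n2-\frac2{m-1}$ if $m\ge4$, and $s>\frac n2-\frac34-\frac1{4(n-1)}$ if $m=3$.

*Large data and large time.* Dehman, Gérard and Lebeau [DGL] and Laurent [L2] control large $H^1$ data for defocusing energy-subcritical equations in dimensions two and three. They assume the geometric control condition and a unique continuation property. Loyola [Lo] removed the second assumption. Laurent [L1] treats the cubic equation of either sign in dimension one. In all these results the control time depends on the size of the data.

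For the defocusing cubic equation on $\mathbb T^d$, $d\le3$, Le Balc'h and Martin [LM] bound the null control time by $C\log(1+E)$, where $E$ is the energy. Their control region contains a neighbourhood of all faces of the fundamental cube. They ask whether the time can be taken independent of the data, or arbitrarily small, and whether the condition on $\omega$ can be weakened. The question of a minimal time is already raised in [L1].

*Large data and small time.* Zhang and Li [ZL] obtain exact controllability for globally Lipschitz nonlinearities under a convexity condition, and for logarithmic nonlinearities in dimension one. For polynomial nonlinearities, small-time results are known with controls acting on the whole torus: approximate controllability by finitely many Fourier modes [Sa], and bilinear exact controllability on the circle [N].

### New results

Let $X^{s,b}_T$ be the usual Bourgain space on $[0,T]$, as in [RZ]. For $b>1/2$ it embeds in $C([0,T];\mathcal H^s)$.

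**Theorem 1.** *Let $n\ge2$, and let $F$ be as in (2), with $\alpha_1,\alpha_2\ge1$ and $\alpha_1\ne\alpha_2$. In the Dirichlet case assume that $F(-u)=-F(u)$. Let*
$$s>\frac n2-\frac2{m-1}.$$
*There is $b\in(\frac12,1)$ with the following property. For every nonempty open set $\omega$, every $T>0$ and all $u_0,u_1\in\mathcal H^s$, there is a control $h\in L^2(0,T;\mathcal H^s)$, supported in $[0,T]\times\omega$, for which (1) has a solution $u\in X_T^{s,b}$ with*
$$u(0)=u_0,\qquad u(T)=u_1.$$

The theorem covers $F=\pm|u|^{2p}u$ for every integer $p\ge1$ and every $n\ge2$. With $F=-|u|^2u$ and $s=1$, it answers the controllability questions of [LM] on $\mathbb T^2$ and $\mathbb T^3$, for arbitrary $\omega$. Controls of the form $ia(x)h$ used in [RZ] are obtained by taking for $\omega$ a small ball on whose closure $a\neq0$.

The condition $\alpha_1\ne\alpha_2$ cannot be dropped, although the local theorem of [RZ] does not need it.

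**Proposition 2.** *Let $F=\lambda|u|^m$, with $m\ge2$ even and $\lambda\ne0$, and suppose that $\omega$ is not dense. Then some smooth initial state cannot be steered to $0$ in any time.*

We do not treat $n=1$, the critical value of $s$, or the pure powers $u^m$ and $\bar u^m$. We give no bound on the cost of the control.

### Method

During a time of order $\varepsilon$, the control emits three wave packets of frequency $\varepsilon^{-1}$ and amplitude $\varepsilon^{-1/m}$. They travel along dense geodesics, collide at a chosen point, and are absorbed on returning to $\omega$. Their frequencies are resonant, so the collision adds a low-frequency function of size one to the state. These increments span a dense subspace.

The main difficulty is to remove all the other oscillations created in the process, accurately in $H^s$, when the state itself is only in $H^s$. We do this in Bourgain spaces with weights centred at the frequencies of these oscillations.

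Several earlier ideas are used. Exploiting the nonlinearity along a large auxiliary trajectory is in the spirit of Coron's return method [C]. Generating new directions by fast oscillations comes from the Agrachev–Sarychev method, see [Sa]. The expansion is a form of multiphase weakly nonlinear geometric optics [CDS]. Colliding waves serve as artificial sources in inverse problems [KLU].

## 2. Conventions and quoted results

We work on $M$ in all cases. In the periodic case let $G=\{I\}$ and $\chi=1$. Otherwise let $G$ be the group of diagonal matrices with entries $\pm1$, with $\chi=\det$ for Dirichlet conditions and $\chi=1$ for Neumann conditions. Call $u$ *symmetric* if $u\circ g=\chi(g)u$ for all $g\in G$.

By reflection, $\mathcal H^s$ is the symmetric subspace of $H^s(M)$. The projection onto it is
$$\Pi u=|G|^{-1}\sum_{g\in G}\chi(g)\,u\circ g .$$
We replace $\omega$ by the union of its reflections. Under the hypotheses of Theorem 1, $m\ge3$, $s>0$, $\chi^m=\chi$, and $F$ preserves symmetry.

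Besides standard facts about Bourgain spaces [T], we use two published results.

**(A) Strichartz estimate** (Bourgain–Demeter [BD]; see also [KV]). If $\hat f$ is supported in a ball of radius $N\ge1$, then for every $\eta>0$
$$\|e^{it\Delta}f\|_{L^4([0,1]\times M)}\le C_\eta N^{\frac n4-\frac12+\eta}\|f\|_{L^2}.$$
The centre of the ball is arbitrary, by Galilean invariance.

**(B) Linear observability** (Jaffard [J], Komornik [K]). For every nonempty open $\omega'\subset M$ and every $T>0$,
$$\|f\|_{L^2}^2\le C\int_0^T\|e^{it\Delta}f\|^2_{L^2(\omega')}\,dt .$$

Fix $\beta\in[\frac1m,\frac1{m-1})$ and $\eta\in(0,1)$ such that $s>\frac n2-2\beta+2\eta$. Set
$$\theta=1-(m-1)\beta\in(0,\tfrac1m],\qquad \kappa=\frac{\theta}{2(s+1)}.$$

For $0<\varepsilon\le1$ we use the fast time $\tau=t/\varepsilon$, and we write
$$\mathcal L=i\partial_\tau+\varepsilon\Delta,\qquad \mathcal E(u)=\mathcal Lu+\varepsilon F(u),\qquad \mathcal Df(\tau)=-i\int_0^\tau e^{i\varepsilon(\tau-\tau')\Delta}f(\tau')\,d\tau' .$$
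Then $\mathcal L\mathcal Df=f$, and (1) becomes $\mathcal E(u)=\varepsilon h$. Constants never depend on $\varepsilon$. The letter $\psi$ denotes a function of time in $C_c^\infty(\mathbb R)$.

## 3. Estimates on the fast time scale

Let $\zeta=(\sigma,\xi)\in\mathbb R\times\Lambda^*$ be the frequency dual to $(\tau,x)$. Put
$$\mu=\sigma+\varepsilon|\xi|^2,\qquad \|v\|_{X^p}=\|\langle\mu\rangle^p\hat v\|_{L^2}.$$
The symbol of $\mathcal L$ is $-\mu$.

**Lemma 3.** *There is $c\in(0,\frac12)$ such that, for $0\le\ell\le m-1$, every unit interval $I$ and all $\xi_1,\dots,\xi_\ell\in\mathbb R^n$,*
$$\|vv'v_1\cdots v_\ell\|_{L^1(I\times M)}\le C\varepsilon^{-\ell\beta}\|v\|_{X^c}\|v'\|_{X^c}\prod_{i=1}^\ell\|\langle D_x-\xi_i\rangle^sv_i\|_{X^b}$$
*whenever $b>\frac12$. The constant is independent of $I$ and of the $\xi_i$.*

*Proof.* Let $P_B$ project onto the spatial frequencies in a ball $B$ of radius $N\ge1$. Bernstein's inequality and (A), rescaled in time, give
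$$\|P_Be^{i\varepsilon\tau\Delta}f\|_{L^4(I\times M)}\le CN^{\frac n4+\frac\eta2}(1+\varepsilon N^2)^{-\frac14}\|f\|_{L^2}.$$
Writing $v$ as a superposition of modulated free solutions gives the same bound for $P_Bv$, with $\|v\|_{X^{c_1}}$ on the right, for any $c_1>\frac12$. Bernstein's inequality and Sobolev embedding in time also give $\|P_Bv\|_{L^4}\le CN^{n/4}\|v\|_{X^{1/4}}$. Interpolating, with weight $\eta$ on the second bound, we get
$$\|P_Bv\|_{L^4(I\times M)}\le CN^{\frac n4+\eta}(1+\varepsilon N^2)^{-\frac14}\|v\|_{X^c}.$$
Here $c=(1-\eta)c_1+\eta/4$, which is less than $\frac12$ if $c_1$ is close to $\frac12$.

Following Bourgain, decompose $v$ into frequency cubes of side $N$. The products of the pieces with $P_Bv_1$ are almost orthogonal in $L^2_x$. Hence
$$\|v\,P_Bv_1\|_{L^2(I\times M)}\le CN^{\frac n2+2\eta}(1+\varepsilon N^2)^{-\frac12}\|v\|_{X^c}\|v_1\|_{X^c}.\tag{3}$$
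We also have $\|P_Bv_1\|_{L^\infty}\le CN^{n/2}\|v_1\|_{X^b}$.

Now split each $v_i$ into dyadic pieces $\langle\xi-\xi_i\rangle\sim N_i$. By symmetry assume $N_1\ge\dots\ge N_\ell$. Put $\rho_i=1+\varepsilon N_i^2$ for $i\le\ell$, and $\rho_i=1$ for $\ell<i\le m-1$. Estimate $vv_1$ and $v'v_2$ by (3), and the other factors in $L^\infty$. If $v_1$ or $v_2$ is absent, use the $L^2$ norm of $v$ or $v'$ instead.

The resulting constant is at most $C(\rho_1\rho_2)^{-1/2}\prod_{i\le\ell} N_i^{n/2+2\eta-s}$. Since $m-1\ge2$ and the $\rho_i\ge1$ are nonincreasing,
$$(\rho_1\rho_2)^{1/2}\ge\prod_{i=1}^{m-1}\rho_i^{1/(m-1)}\ge\prod_{i=1}^\ell(\varepsilon N_i^2)^\beta .$$
The dyadic sums converge by the choice of $\beta$ and $\eta$. ∎

From now on fix $b\in(\frac12,1-c)$.

### Weights centred at an oscillation

Define
$$w(\sigma,\xi)=1+|\xi|+\min(|\sigma|,\varepsilon^{-1}).$$
For a *type* $\gamma=(\nu,k)\in\mathbb R\times\mathbb R^n$, and for an extra symbol $*$, set
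$$w_\gamma(\zeta)=w(\zeta-\gamma/\varepsilon),\qquad w_*(\zeta)=\varepsilon^{-1}+|\xi|,\qquad \|u\|_{\gamma,p}=\|w_\gamma^s\langle\mu\rangle^p\hat u\|_{L^2}.$$
The norm $\|u\|_{*,p}$ is defined in the same way. The weight $w$ is even, and for each fixed type $\gamma$,
$$w(\zeta+\zeta')\le w(\zeta)+w(\zeta')-1\le w(\zeta)w(\zeta'),\qquad w_*\approx\varepsilon^{-1}+w_\gamma .\tag{4}$$
Both $\|u\|_{0,b}$ and $\|u\|_{*,b}$ control $\sup_\tau\|u(\tau)\|_{H^s}$.

Multiplication by $\psi(\tau)$ is bounded in all these norms. So is multiplication by a fixed function in $C_c^\infty(\mathbb R\times M)$, when applied to functions with spatial frequencies $|\xi|\le C/\varepsilon$. Indeed, in both cases a frequency shift by $\zeta'$ changes the full weight by a factor at most $C\langle\zeta'\rangle^{C}$, and Young's inequality applies.

Put $d_\gamma=\nu+|k|^2$, and call $\gamma$ *characteristic* if $d_\gamma=0$. With $(\sigma',\xi')=\zeta-\gamma/\varepsilon$, we have
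$$\mu=d_\gamma/\varepsilon+\sigma'+2k\cdot\xi'+\varepsilon|\xi'|^2.\tag{5}$$

**Lemma 4.** *If $\gamma$ is characteristic (for example $\gamma=0$), or if $\gamma=*$, then*
$$\|\psi\mathcal Df\|_{\gamma,b}\le C\|f\|_{\gamma,b-1}.$$
*Moreover $\|\psi e^{i\varepsilon\tau\Delta}u_0\|_{0,b}\le C\|u_0\|_{H^s}$.*

*Proof.* If $d_\gamma=0$, then (5) and the inequality $\min(\varepsilon|\xi'|^2,\varepsilon^{-1})\le|\xi'|$ give
$$w_\gamma\approx1+|\xi'|+\min(|\mu|,\varepsilon^{-1}).$$
Fix $\xi$ and conjugate by the free flow. In all the stated cases, $w_\gamma^s$ is then equivalent to a weight $\rho(\mu)$ satisfying
$$\rho(0)\le\rho(\mu),\qquad \rho(\mu+\mu')\le\rho(\mu)(1+|\mu'|)^s.$$
This gives the second assertion. It also reduces the first to an estimate for $\psi\int_0^\tau y$, where $y$ is a scalar function.

Define $Y$ by $\hat Y=1_{|\mu|>1}\hat y/(i\mu)$. Then
$$\|\rho\langle\mu\rangle^b\widehat{\psi Y}\|_{L^2}\le C\|\rho\langle\mu\rangle^{b-1}\hat y\|_{L^2}.$$
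The remainder $\int_0^\tau y-Y$ equals $-Y(0)+\int_0^\tau y_{\rm low}$, where $\hat y_{\rm low}=1_{|\mu|\le1}\hat y$. Since $b>\frac12$, this function and each of its derivatives are bounded on $\operatorname{supp}\psi$ by $C\|y\|_{H^{b-1}}$. Its contribution is therefore at most
$$C\rho(0)\|y\|_{H^{b-1}}\le C\|\rho\langle\mu\rangle^{b-1}\hat y\|_{L^2}.\qquad∎$$

Let $\varepsilon$ run through a sequence tending to $0$. A *wave of type $\gamma$* is a family
$$V=A(\tau,x)e^{i\zeta_\varepsilon\cdot(\tau,x)},\qquad \zeta_\varepsilon\in\mathbb R\times\Lambda^*,\qquad\zeta_\varepsilon-\gamma/\varepsilon\to0,$$
with a fixed *amplitude* $A\in C_c^\infty((0,\infty)\times M)$. Products and conjugates of waves are waves. Types add under products and change sign under conjugation. For every $p$, the function $w_\gamma^p\hat V$ is bounded in $L^1\cap L^2$. A wave of type $0$ converges to its amplitude in $C_c^\infty$.

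**Lemma 5.** *Let $V$ be a wave of type $\gamma_0$, or let $V=1$ and $\gamma_0=0$. Let $1\le d\le m$, and let each $\tilde u_i$ be $u_i$ or $\bar u_i$. Then*
$$\|\psi V\tilde u_1\cdots\tilde u_d\|_{\gamma,-c}\le C\varepsilon^{-(d-1)\beta}\prod_{i=1}^d\|u_i\|_{\gamma_i,b},$$
*where $\gamma=\gamma_0\pm\gamma_1\pm\dots\pm\gamma_d$, with minus signs for conjugated factors. If at least one of $\gamma_1,\dots,\gamma_d$ is $*$, the estimate holds with $\gamma=*$.*

*Proof.* Write the output frequency as $\zeta=\zeta_\psi+\zeta_0\pm\zeta_1\pm\dots\pm\zeta_d$. By (4),
$$w_\gamma(\zeta)\le C\,w(\zeta_\psi)\,w_{\gamma_0}(\zeta_0)\sum_{i=1}^dw_{\gamma_i}(\zeta_i).$$
This also holds in the case $*$. To see it, first count each $*$ as the type $0$, and then use (4), $w_0\le Cw_*$ and $\varepsilon^{-1}\le w_*$.

Argue by duality against $v\in X^c$, and replace all Fourier transforms by their absolute values. The function $w^s|\hat\psi|$ is dominated by the Fourier transform of $Ce^{-|\tau|}$. The function with Fourier transform $w_{\gamma_0}^s|\hat V|$ is uniformly bounded.

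In each of the $d$ resulting terms, one factor $u_i$ carries the weight $w_{\gamma_i}^s$. Use that factor as $v'$ in Lemma 3. For the others, use $w_{\gamma_j}\ge\langle\xi-k_j/\varepsilon\rangle$ or $w_*\ge\langle\xi\rangle$. Finally, sum over unit intervals using the factor $e^{-|\tau|}$. ∎

For $\varepsilon=1$, the norm $\|\cdot\|_{0,p}$ is equivalent to the $X^{s,p}$ norm. Since $b+c<1$, Lemma 5 gives the usual local existence and uniqueness for (1) in $X^{s,b}_T$. Lemma 3 shows that $F(u)$ is integrable for $u\in X_T^{s,b}$. Since $\frac12<b<1$, solutions on adjacent intervals with matching endpoint values can be concatenated in this class.

## 4. Small data

The next lemma follows the argument of [RZ]. We include it because our range of $s$ is larger when $m=3$.

**Lemma 6.** *For every $T>0$, each sufficiently small $u_0\in\mathcal H^s$ can be steered to $0$ in time $T$.*

*Proof.* Take $\varepsilon=1$. Choose a nonzero, real, $G$-invariant function $\rho\in C_c^\infty(\omega)$. By (B), the operator
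$$S=\int_0^Te^{-it\Delta}\rho^2e^{it\Delta}\,dt$$
is invertible on $L^2$. It commutes with $\Pi$.

Let $T_y$ be translation by $y$. The operator $S_y=T_yST_{-y}$ is obtained by translating $\rho$, so it depends smoothly on $y$ in operator norm. Differentiating the identity $T_yS^{-1}f=S_y^{-1}T_yf$ shows that $S^{-1}$ is bounded on $H^j$ for all integers $j\ge0$. By interpolation it is bounded on $H^s$.

Thus
$$\mathcal K\phi=i1_{[0,T]}\rho^2e^{it\Delta}S^{-1}e^{-iT\Delta}\phi$$
defines a bounded operator $\mathcal H^s\to L^2(\mathbb R;\mathcal H^s)$, and $(\mathcal D\mathcal K\phi)(T)=\phi$.

Let $\psi=1$ near $[0,T]$, and put $v[u]=e^{it\Delta}u_0-\mathcal D(\psi F(u))$. The polynomial $F$ vanishes to second order at $0$. By Lemmas 4 and 5, for small $u_0$ the map
$$u\mapsto\psi\big(v[u]-\mathcal D\mathcal K(v[u](T))\big)$$
is a contraction on a small ball of symmetric functions in $X^{s,b}$. Its fixed point is the required trajectory. ∎

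## 5. Absorbing oscillations

### Choice of directions

For $e,e'\in\mathbb R^n$, let $\Gamma$ be the additive group of all types
$$\big(-j|e|^2-j'|e'|^2,\ Pe+Qe'\big),$$
where $j,j'\in\mathbb Z$ and $P,Q$ are diagonal integer matrices. It is invariant under $(\nu,k)\mapsto(\nu,gk)$ for $g\in G$. Call $k\in\mathbb R^n$ *irrational* if $K\cdot k\ne0$ for all $K\in\Lambda^*\setminus\{0\}$.

**Lemma 7.** *There are orthogonal vectors $e,e'$ such that:*

1. *$Pe+Qe'=0$ implies $P=Q=0$, for diagonal integer matrices $P,Q$;*
2. *if $(\nu,k)\in\Gamma\setminus\{0\}$ is characteristic, then $k$ is irrational.*

*Proof.* Since $n\ge2$, the set $Z=\{(e,e'):e\ne0,\ e\cdot e'=0\}$ is a connected real-analytic manifold. Its closure contains $\mathbb R^n\times\{0\}$ and $\{0\}\times\mathbb R^n$. Consider the countably many polynomials
$$|Pe+Qe'|^2-j|e|^2-j'|e'|^2,\qquad K\cdot(Pe+Qe')\quad(K\in\Lambda^*).$$
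Each vanishes either identically on $Z$ or on a null subset of $Z$. Choose $(e,e')$ outside all these null sets.

If a polynomial of the first kind vanishes at $(e,e')$, it vanishes on $\overline Z$. Hence $P^2=jI$ and $Q^2=j'I$. Likewise, if a polynomial of the second kind vanishes at $(e,e')$, then $PK=QK=0$. Applied to all $K$, the latter fact proves the first assertion.

For a nonzero characteristic type, $P^2=jI$ and $Q^2=j'I$ with $(j,j')\ne(0,0)$. So $P$ or $Q$ is invertible, and $K\cdot k=0$ forces $K=0$. ∎

Fix these vectors $e,e'$.

**Lemma 8.** *If $k$ is irrational, there is a real $\Theta_k\in C^\infty(\mathbb R\times M)$ such that $\Theta_k=1$ for $\tau\le0$, $\Theta_k=0$ for large $\tau$, and $(\partial_\tau+2k\cdot\nabla)\Theta_k$ is supported in $\mathbb R\times\omega$.*

*Proof.* By Kronecker's theorem, every forward ray in direction $k$ is dense in $M$. By compactness, there are a finite open cover $(O_i)$ of $M$ and nondegenerate compact intervals $I_i\subset(0,\infty)$ such that $O_i+2\tau k\subset\omega$ for $\tau\in I_i$.

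Let $(\phi_i)$ be a partition of unity subordinate to this cover. Let $\eta_i$ be smooth, equal to $1$ to the left of $I_i$ and to $0$ to its right. Take
$$\Theta_k(\tau,x)=\sum_i\eta_i(\tau)\phi_i(x-2\tau k).\qquad∎$$

### Classes of families

We use three vector spaces of families indexed by $\varepsilon$. Finitely many values of $\varepsilon$ may always be discarded.

* $\mathcal P^p$ consists of the finite sums $\sum_{\gamma\in\Gamma}u_\gamma$ such that $\sup_\varepsilon\|\psi u_\gamma\|_{\gamma,p}<\infty$ for every $\psi$, and each $u_\gamma$ with $\gamma\ne0$ is supported in a compact subset of $(0,\infty)\times M$. The set of types and these compact sets are independent of $\varepsilon$.
* $\mathcal R^p$ consists of the families with $\sup_\varepsilon\|\psi u\|_{*,p}<\infty$ for every $\psi$.
* $\mathcal C$ consists of the families in $L^2_{\rm loc}(\mathbb R;H^s)$ supported in $\mathbb R\times\omega$. No bound in $\varepsilon$ is required.

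The projection $\Pi$ preserves all three spaces. Waves with types in $\Gamma$ belong to $\mathcal P^0\subset\mathcal P^{b-1}$. By (4),
$$\varepsilon^s\mathcal P^p\subset\mathcal R^p.\tag{6}$$

Suppose that $U=\varepsilon^{-1/m}W+q$, where $W$ is a finite sum of waves with types in $\Gamma$ and $q\in\mathcal P^b$. Then, for $q'\in\mathcal P^b$ and $p\ge0$,
$$\varepsilon\big(F(U+\varepsilon^pq')-F(U)\big)\in\varepsilon^{\theta+p}\mathcal P^{b-1}.\tag{7}$$
Also, if $\|z\|_{*,b}\le1$ and $\|z'\|_{*,b}\le1$,
$$\big\|\psi\,\varepsilon\big(F(U+z)-F(U+z')\big)\big\|_{*,b-1}\le C\varepsilon^\theta\|z-z'\|_{*,b}.\tag{8}$$

To prove (7) and (8), expand the polynomials. Each term has $j$ wave factors and $d\ge1$ other factors, with $j+d\le m$. Lemma 5 applies because $b-1<-c$. It gives the factor
$$\varepsilon^{1-j/m-(d-1)\beta}\le\varepsilon^{1-(m-1)\beta}=\varepsilon^\theta.$$
In (7), a product of nonzero type contains a factor of nonzero type, so it has the required support.

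The next lemma solves the linear equation approximately, with a control that removes every oscillating component after a finite fast time.

**Lemma 9.** *For every $f=\sum f_\gamma\in\mathcal P^{b-1}$ there is $q=\sum q_\gamma\in\mathcal P^b$, with $q(0)=0$ and type-zero component $\mathcal Df_0$, such that*
$$\mathcal Lq-f\in\mathcal C+\varepsilon^\kappa\mathcal P^{b-1}+\varepsilon^{-\kappa s}\mathcal R^{b-1}.\tag{9}$$
*If each $f_\gamma$ is a finite sum of waves of type $\gamma$, then*
$$\mathcal Lq-f\in\mathcal C+\varepsilon\mathcal P^{b-1}+\varepsilon^{1-\kappa(s+1)}\mathcal R^{b-1}.\tag{10}$$

*Proof.* We treat each component separately. For $\gamma=0$, take $\mathcal Df_0$ and use Lemma 4. So let $f=f_\gamma$, with $\gamma=(\nu,k)\ne0$, and use the variables $(\sigma',\xi')$ of (5).

*Truncation.* Put $R=\varepsilon^{\kappa-1}\le\varepsilon^{-1}$. Choose $\varphi\in C_c^\infty(\mathbb R)$ with $\hat\varphi(\sigma)=1+O(|\sigma|^{s+1})$ near $0$. This only requires prescribing finitely many moments. Define $f'$ by
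$$\widehat{f'}=\mathfrak m\hat f,\qquad\mathfrak m=\hat\varphi(\sigma'/R)\,1_{|\xi'|\le R}.$$
The time support grows by $O(1/R)$, so it stays in a fixed compact subset of $(0,\infty)$. The multiplier satisfies
$$|1-\mathfrak m|\le C\min(1,w_\gamma/R)^{s+1},\qquad(1+|\sigma'|+|\xi'|)\,|\mathfrak m|\le C\min(R,w_\gamma).\tag{11}$$
By (4), $w_*\min(1,w_\gamma/R)\le C\varepsilon^{-\kappa}w_\gamma$. Therefore
$$w_*^s|1-\mathfrak m|\le C\varepsilon^{-\kappa s}w_\gamma^s\min(1,w_\gamma/R).$$
It follows that $f-f'\in\varepsilon^{-\kappa s}\mathcal R^{b-1}$. If $f$ is a sum of waves, it can absorb an extra power of $w_\gamma$, and we gain a further factor $R^{-1}=\varepsilon^{1-\kappa}$.

It now suffices to find $q\in\mathcal P^b$ of type $\gamma$ such that $\mathcal Lq-f'$ is the sum of an element of $\mathcal C$ and an error $E$ satisfying
$$\|E\|_{\gamma,b-1}\le C\varepsilon\big\|\min(R,w_\gamma)\,w_\gamma^s\langle\mu\rangle^{b-1}\hat f\big\|_{L^2},\tag{12}$$
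with $E$ supported in a fixed compact subset of $(0,\infty)\times M$. Indeed, the right side of (12) is $O(\varepsilon^\kappa)$ in general and $O(\varepsilon)$ for waves.

*Noncharacteristic types.* Take $q=-\varepsilon f'/d_\gamma$. By (5) and (11), $\varepsilon\langle\mu\rangle|\mathfrak m|\le C$. Hence $\|q\|_{\gamma,b}\le C\|f\|_{\gamma,b-1}$. The Fourier transform of $E=\mathcal Lq-f'$ is
$$\varepsilon d_\gamma^{-1}\big(\sigma'+2k\cdot\xi'+\varepsilon|\xi'|^2\big)\mathfrak m\hat f,$$
so (11) gives (12).

*Characteristic types.* By Lemma 7, $k$ is irrational. Let $\Theta$ be a time translate of $\Theta_k$ that equals $1$ on the support of $f'$. Put
$$y=\mathcal Df',\qquad q=\Theta y.$$
The function $y$ vanishes before the support of $f'$, and $\Theta$ vanishes for large $\tau$. Thus $q$ is supported in a fixed compact subset of $(0,\infty)\times M$. The spatial frequencies of $y$ satisfy $|\xi|\le C/\varepsilon$. Lemma 4 and the multiplication property stated after (4) therefore give $\|q\|_{\gamma,b}\le C$. Finally,
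$$\mathcal Lq-f'=i(\partial_\tau\Theta+2k\cdot\nabla\Theta)\,y+2\varepsilon\nabla\Theta\cdot(\nabla-ik/\varepsilon)y+\varepsilon(\Delta\Theta)y .$$
The first term belongs to $\mathcal C$. The operator $\nabla-ik/\varepsilon$ has symbol $i\xi'$ and commutes with $\mathcal D$. So the last two terms satisfy (12), by Lemma 4 and (11). ∎

If $f$ is symmetric, we may replace $q$ by $\Pi q$ in (9) and (10).

## 6. Adding a prescribed increment to the state

Let $r=\alpha_1-\alpha_2\ne0$, and set
$$k_1=2e,\qquad k_2=(1-r)e+e',\qquad k_3=(1+r)e+e'.$$
These vectors satisfy the resonance relations
$$rk_1+k_2=k_3,\qquad r|k_1|^2+|k_2|^2=|k_3|^2.\tag{13}$$
Since $e\perp e'$, the characteristic types $(-|k_j|^2,k_j)$ belong to $\Gamma$. By Lemma 7, each $k_j$ is nonzero and irrational.

By Dirichlet's simultaneous approximation theorem, there are a sequence $\varepsilon\to0$ and vectors $K_j=K_j(\varepsilon)\in\Lambda^*$ with $K_j-k_j/\varepsilon\to0$ for $j=1,2,3$. We use this sequence from now on.

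Fix $\tau_0$ so large that the functions
$$\vartheta_j(\tau,x)=\Theta_{k_j}(\tau-\tau_0-1,x)\,\Theta_{-k_j}(\tau_0-1-\tau,x)$$
belong to $C_c^\infty((0,\infty)\times M)$. They equal $1$ for $|\tau-\tau_0|\le1$, and $(\partial_\tau+2k_j\cdot\nabla)\vartheta_j$ is supported in $\mathbb R\times\omega$.

Given $a=(a_1,a_2,a_3)\in C^\infty(M)^3$, define
$$A_j=\vartheta_j(\tau,x)\,a_j\big(x-2(\tau-\tau_0)k_j\big),\qquad V_j=A_je^{i(K_j\cdot x-\varepsilon|K_j|^2\tau)},$$
$$W_j=\sum_{g\in G}\chi(g)V_j(\tau,gx),\qquad W=W_1+W_2+W_3.$$
The term with indices $(j,g)$ is a wave of type $(-|k_j|^2,gk_j)\in\Gamma$. We compute
$$\mathcal LV_j=e^{i(K_j\cdot x-\varepsilon|K_j|^2\tau)}\Big(i(\partial_\tau+2k_j\cdot\nabla)A_j+2i\varepsilon(K_j-k_j/\varepsilon)\cdot\nabla A_j+\varepsilon\Delta A_j\Big).$$
Hence
$$\mathcal LW\in\mathcal C+\varepsilon\mathcal P^{b-1}.\tag{14}$$

Expand $f=\lambda W^{\alpha_1}\overline W^{\alpha_2}$ into waves, and let $f_0$ be the sum of the terms of type $0$. Reflections permute these terms up to the factor $\chi^m=\chi$, so $f_0$ is symmetric. Define
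$$\Phi(a)=i\int_0^\infty\lim_{\varepsilon\to0}f_0(\tau,\cdot)\,d\tau\in\mathcal H^s.$$
The limit is simply the sum of the amplitudes of the terms of type $0$.

**Proposition 10.** *Let $u_0\in\mathcal H^s$, $a\in C^\infty(M)^3$ and $\delta>0$. There are $t_1\in(0,\delta)$ and a solution $u\in X_{t_1}^{s,b}$ of (1), with control in $L^2(0,t_1;\mathcal H^s)$, such that*
$$u(0)=u_0,\qquad\|u(t_1)-u_0-\Phi(a)\|_{H^s}<\delta.$$

*Proof.* All the functions below are taken symmetric, by applying $\Pi$.

*Step 1: the first approximation.* Apply Lemma 9 to $f=\lambda W^{\alpha_1}\overline W^{\alpha_2}$, and call the result $q$. Put
$$U_0=\varepsilon^{-1/m}W+e^{i\varepsilon\tau\Delta}u_0-q.$$
Then $U_0(0)=u_0$, and $e^{i\varepsilon\tau\Delta}u_0-q\in\mathcal P^b$ by Lemma 4. The form (2) of $F$ gives
$$\varepsilon F(\varepsilon^{-1/m}W)-f\in\varepsilon^{1/m}\mathcal P^{b-1}.$$
Combine this with (7), (10) and (14). Since $\theta\le\frac1m\le\frac13$ and $\kappa(s+1)=\theta/2$, we obtain the case $j=0$ of
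$$\mathcal E(U_j)\in\mathcal C+\varepsilon^{\theta+j\kappa}\mathcal P^{b-1}+\varepsilon^{\theta/2}\mathcal R^{b-1}.\tag{15}$$

*Step 2: finitely many corrections.* Suppose that (15) holds, with middle term $\varepsilon^{\theta+j\kappa}f^{(j)}$. Let $q^{(j)}$ be given by Lemma 9 for $f^{(j)}$, and set
$$U_{j+1}=U_j-\varepsilon^{\theta+j\kappa}q^{(j)}.$$
By (9) and (7), the middle term is replaced by an element of
$$\mathcal C+\varepsilon^{\theta+(j+1)\kappa}\mathcal P^{b-1}+\varepsilon^{\theta+j\kappa-\kappa s}\mathcal R^{b-1}+\varepsilon^{2\theta+j\kappa}\mathcal P^{b-1}.$$
As $\kappa s\le\theta/2$ and $\kappa\le\theta$, this proves (15) for $j+1$.

Stop at an integer $J$ with $J\kappa\ge s$. By (6), $U=U_J$ satisfies
$$\mathcal E(U)=H+\varrho,\qquad H\in\mathcal C,\qquad\varrho\in\varepsilon^{\theta/2}\mathcal R^{b-1},\qquad U(0)=u_0 .$$

*Step 3: the final state.* Choose $L$, independent of $\varepsilon$, beyond the time supports of $W$ and of all components of nonzero type in $q,q^{(0)},\dots,q^{(J-1)}$. There are finitely many such components. At time $L$ only components of type $0$ remain, and these are bounded in $H^s$. Therefore
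$$U(L)=e^{i\varepsilon L\Delta}u_0+i\int_0^Le^{i\varepsilon(L-\tau)\Delta}f_0(\tau)\,d\tau+O_{H^s}(\varepsilon^\theta).$$
This converges to $u_0+\Phi(a)$ in $H^s$ as $\varepsilon\to0$.

*Step 4: an exact solution.* Let $\psi=1$ near $[0,L]$. By Lemma 4 and (8), for small $\varepsilon$ the map
$$z\mapsto-\psi\,\mathcal D\Big(\psi\big[\varrho+\varepsilon F(U+z)-\varepsilon F(U)\big]\Big)$$
is a contraction on the symmetric functions with $\|z\|_{*,b}\le1$. Its fixed point satisfies $z(0)=0$ and $\|z\|_{*,b}\le C\varepsilon^{\theta/2}$.

Thus $u=U+z$ solves $\mathcal E(u)=H$ on $[0,L]$, with $u(0)=u_0$ and $u(L)\to u_0+\Phi(a)$ in $H^s$. Fix a small $\varepsilon$ and return to the time $t=\varepsilon\tau$. We obtain a solution in $X^{s,b}_{t_1}$, with $t_1=\varepsilon L$ and control $h(t)=\varepsilon^{-1}H(t/\varepsilon)$. ∎

## 7. The increments generate a dense set

**Proposition 11.** *Finite sums of functions $\Phi(a)$, with $a\in C^\infty(M)^3$, are dense in $\mathcal H^s$.*

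*Proof.* Let $Y$ be the closure of the set of such sums. For $z\in\mathbb C$ we have $\Phi(za)=z^{\alpha_1}\bar z^{\alpha_2}\Phi(a)$. Since $\alpha_1\ne\alpha_2$, the factor $z^{\alpha_1}\bar z^{\alpha_2}$ takes every complex value. So $Y$ is a closed complex subspace.

The function $\Phi(z_1a_1,z_2a_2,z_3a_3)$ is a polynomial in the $z_j,\bar z_j$ with values in $Y$. All its coefficients therefore lie in $Y$. We compute the coefficient of $z_1^{\alpha_1-1}\bar z_1^{\alpha_2-1}z_2\bar z_3$. It comes from the terms of type $0$ in
$$\lambda\alpha_1\alpha_2\,W_1^{\alpha_1-1}\,\overline{W_1}^{\,\alpha_2-1}\,W_2\overline{W_3}.$$

*The resonant terms.* Index a term by $g_1,\dots,g_{m-2},g,g'\in G$, where $g$ and $g'$ belong to the last two factors. The time component of its type vanishes by (13). By the first assertion of Lemma 7, the space component vanishes exactly when
$$g'=g,\qquad\sum_{i=1}^{m-2}\pm g_i=rg.\tag{16}$$
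The sum has $\alpha_1-1$ plus signs and $\alpha_2-1$ minus signs. For each $g$, the number $N_0$ of solutions is the same. It is positive, because $g_i=g$ for all $i$ is a solution.

In each diagonal position, (16) says that exactly $\alpha_2-1$ of the matrices $\pm g_ig$ have entry $-1$. Hence $\prod_i(g_ig)=I$. Every term satisfying (16) thus carries the same sign
$$\chi(g)^2\prod_i\chi(g_i)=\chi(g)^m=\chi(g).$$

*Localization.* Fix $x_0\in M$. Take $a_1=1$, and let $a_2,a_3$ be supported in the ball of radius $\delta$ about $x_0$. Write $t=\tau-\tau_0$. On the support of $A_2\overline{A_3}$, the time $t$ lies in a fixed bounded interval, and
$$\operatorname{dist}(4rt\,e,\Lambda)\le2\delta,$$
because $2(k_3-k_2)=4re$. The vector $e$ is irrational and $n\ge2$, so $\mathbb Re\cap\Lambda=\{0\}$. For small $\delta$ it follows that $|t|\le C\delta$ and $\operatorname{dist}(x,x_0)\le C\delta$ on this support.

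At those times all the $\vartheta_j$ equal $1$ on the whole of $M$. So the coefficient under consideration is $i\lambda\alpha_1\alpha_2N_0|G|\,\Pi\Psi$, where
$$\Psi(x)=\int_{-1}^1a_2(x-2tk_2)\,\overline{a_3(x-2tk_3)}\,dt.$$
Hence $\Pi\Psi\in Y$.

*Modulation.* Use Euclidean coordinates near $x_0$. Fix a smooth $\phi\ge0$, supported in the ball, with $\phi(x_0)>0$. The choice $a_2=a_3=\phi$ gives a smooth function $\Psi_{x_0}\ge0$ with $\Psi_{x_0}(x_0)>0$.

Given $\xi\in\Lambda^*$, choose $\xi_0\in\mathbb R^n$ with $\xi_0\cdot(k_3-k_2)=\xi\cdot k_2$. Take
$$a_2=\phi\,e^{i(\xi+\xi_0)\cdot x},\qquad a_3=\phi\,e^{i\xi_0\cdot x}.$$
The phases depending on $t$ cancel, so $\Psi=e^{i\xi\cdot x}\Psi_{x_0}$. Thus $\Pi(e^{i\xi\cdot x}\Psi_{x_0})\in Y$ for all $\xi\in\Lambda^*$ and all $x_0\in M$.

By compactness, some finite sum $\Psi_+$ of the functions $\Psi_{x_0}$ is positive on $M$. The products of $\Psi_+$ with trigonometric polynomials are dense in $H^s(M)$, and $\Pi$ maps them into $Y$. Therefore $Y=\mathcal H^s$. ∎

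## 8. Proofs of the main results

**Proof of Theorem 1.** Let $\delta>0$ be the smallness threshold of Lemma 6 for the time $T/4$. By Proposition 11, there are $a^1,\dots,a^N$ such that
$$\Big\|u_0+\sum_{j=1}^N\Phi(a^j)\Big\|_{H^s}<\frac\delta2 .$$
Apply Proposition 10 successively with $a^1,\dots,a^N$, each time starting from the state actually reached. Allow each step a time less than $T/(4N)$ and an error less than $\delta/(2N)$.

The increments do not depend on the starting state, so the errors simply add. Before time $T/4$ the state has norm less than $\delta$. Lemma 6 then steers it to $0$, where it stays with zero control. Thus every state can be steered to $0$ in time $T/2$.

The polynomial $\tilde F(v)=\overline{F(\bar v)}$ satisfies the same hypotheses as $F$. Let $v$ be a controlled solution for $\tilde F$ that goes from $\bar u_1$ to $0$ in time $T/2$. Then $u(t)=\overline{v(T-t)}$ is a controlled solution for $F$ on $[T/2,T]$ that goes from $0$ to $u_1$. Concatenating the two trajectories proves the theorem. ∎

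**Proof of Proposition 2.** We use the test-function method, which is familiar from blow-up results for this nonlinearity; see [O]. Choose a nonzero smooth $\phi$ with $0\le\phi\le1$, compactly supported in the domain and away from $\overline\omega$. Put $\varphi=\phi^4$, so that $|\Delta\varphi|\le C\varphi^{1/m}$.

Let $u\in C([0,T];L^2)\cap L^m_{t,x}$ be any controlled solution, and set
$$y(t)=\operatorname{Re}\Big(\frac1{i\lambda}\int u\varphi\,dx\Big).$$
The control vanishes on $\operatorname{supp}\varphi$. By the inequalities of Young and Hölder,
$$y'=\int|u|^m\varphi+\operatorname{Re}\Big(\frac1\lambda\int u\Delta\varphi\Big)\ge\frac12\int|u|^m\varphi-C_0\ge c_0|y|^m-C_0,$$
with $c_0,C_0>0$ independent of $u$, $h$ and $T$. Take $u_0=i\lambda A\phi$, with $A>0$ so large that $c_0y(0)^m>C_0$. Then $y$ is positive and increasing as long as the solution exists. Hence $u(t)$ is never $0$. ∎

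Theorem 1 also gives global controllability from the whole boundary of an arbitrary domain.

**Corollary 12.** *Let $n,F,s$ be as in the periodic case of Theorem 1, and let $D\subset\mathbb R^n$ be a bounded Lipschitz domain. For all $T>0$ and $u_0,u_1\in H^s(D)$, there is $u\in C([0,T];H^s(D))$ solving $iu_t+\Delta u+F(u)=0$ in $(0,T)\times D$, with $u(0)=u_0$ and $u(T)=u_1$.*

*Proof.* Embed $\overline D$ in a large torus and extend $u_0,u_1$ to $H^s$ functions there. Apply Theorem 1 with $\omega$ disjoint from $\overline D$, and restrict the solution to $D$. ∎
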